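\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\mybox}{\,{\scriptstyle\Box}\,}
\newcommand{\VN}{\mathit{VN}}
\newcommand{\Zt}{\mathfrak Z_t}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The centre of the bidual of Fourier algebras]{The centre of the bidual of Fourier algebras: amenability and Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a discrete group $G$, we prove that the topological centre of $A(G)''$ equals $A(G)$ if and only if $G$ is amenable. We also show that the centre can be all of $A(G)''$ when $G$ is infinite. In fact, free Burnside groups of large odd exponent have the Kunze--Stein property, and their Fourier algebras are therefore Arens regular.
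\end{abstract}
\maketitle

The bidual of a Banach algebra $A$ carries the (first) {\it Arens product}
$$\Phi\mybox\Psi=\lim_\alpha\lim_\beta u_\alpha v_\beta\,,$$
where $(u_\alpha)$, $(v_\beta)$ are bounded nets in $A$ tending to $\Phi,\Psi\in A''$ and all limits are weak* limits. The product is weak*--continuous in $\Phi$. Those $\Phi$ for which it is also weak*--continuous in $\Psi$ form the {\it topological centre} $\Zt(A'')$. For commutative $A$ this is the ordinary centre of $A''$. It always contains $A$. One calls $A$ {\it strongly Arens irregular} if $\Zt(A'')=A$, and {\it Arens regular} if $\Zt(A'')=A''$.

\medskip
We study both extremes for the Fourier algebra $A(G)$ of a discrete group $G$, the algebra of coefficients of the left regular representation $\rho$ (see \cite{E}). Its dual is the von Neumann algebra $\VN(G)$. We write $B_\rho(G)$ for the dual of the reduced $C^*$--algebra $C^*_\rho(G)$. The unit ball of $B_\rho(G)$ is the pointwise closure of that of $A(G)$.

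Lau and Losert \cite[Th.\,6.5]{LL} proved that $A(G)$ is strongly Arens irregular when $G$ is amenable. Using radial functions, Losert \cite[Th.\,3]{Lo} showed that this fails when $G$ contains a non-abelian free group. The remaining non-amenable groups were left open in \cite[Rem.\,7]{Lo}. Our first theorem covers all of them.

\begin{Thm}
For a discrete group $G$, the following are equivalent.
\begin{enumerate}
\item[(i)] $G$ is amenable.
\item[(ii)] $\Zt(A(G)'')=A(G)$.
\item[(iii)] If $\Phi\in A(G)''$ and $\Phi\mybox A(G)''=(0)$, then $\Phi=0$.
\item[(iv)] The pointwise products $B_\rho(G)\,\VN(G)$ span a norm--dense subspace of $\VN(G)$.
\end{enumerate}
If $G$ is not amenable, then $A(G)$ has a subspace $Y$ isometric to $l^1$ such that $Y''\subseteq\Zt(A(G)'')$.
\end{Thm}

As for the other extreme, Lau and Wong \cite{LW} showed that an amenable locally compact group with Arens regular Fourier algebra is finite. Forrest \cite{F} proved that regularity of $A(G)$ forces any locally compact $G$ to be discrete and to have only finite amenable subgroups. It has remained open whether $G$ must be finite; see \cite[Rem.\,7]{Lo} and the recent account in \cite[Sec.\,5]{LU}. The answer is negative, and it is negative for the Fig\`a-Talamanca--Herz algebras $A_p(G)$ as well. We write $H^n$ for the subgroup of $H$ generated by all $n$-th powers. For a free group $H$, the quotient $H/H^n$ is a free Burnside group.

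\begin{Thm}
Let $H$ be a non-cyclic torsion-free hyperbolic group. There is $n_0$ such that, for every odd $n\ge n_0$, the infinite group $G=H/H^n$ has an Arens regular Fourier algebra. The algebras $B_\rho(G)$ and $A_p(G)$ $(1<p<\infty)$ are Arens regular too.
\end{Thm}

This follows from the next theorem, which says that these discrete groups exhibit the Kunze--Stein phenomenon known for semisimple Lie groups \cite{Cow}.

\begin{Thm}
For $G$ as in Theorem 2, there are continuous inclusions $B_\rho(G)\subseteq l^q(G)$ for all $q>2$. Equivalently, $l^p(G)*l^2(G)\subseteq l^2(G)$ for all $1\le p<2$.
\end{Thm}

\noindent
Theorem 1 needs only one auxiliary result and is proved first. Most of the paper is taken up by Theorem 3.

\medskip
We fix some notation. An operator $x\in\VN(G)$ is identified with the function $x\delta_e\in l^2(G)\subseteq A(G)$. The operator product is then convolution $*$, and juxtaposition denotes the pointwise product. The canonical trace is $\tr(x)=x(e)$. We have $\|x\|_A=\tr|x|\le\|x\|_2$, where $\|\cdot\|_p$ always denotes the norm of $l^p(G)$.

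It is known that for non-amenable groups the multiplier norm on $A(G)$ is not equivalent to $\|\cdot\|_A$ (see \cite{N}, \cite{Lo0}). We need this in every corner of $\VN(G)$.

\begin{Pro}
Let $G$ be non-amenable, $f\in\VN(G)$ a non-zero projection and $\varepsilon>0$. There is $u\in f*\VN(G)*f$ with $\|u\|_A=1$ and $\|uv\|_A\le\varepsilon\|v\|_A$ for all $v\in A(G)$.
\end{Pro}

\begin{proof}
By Kesten's criterion there is a symmetric finitely supported probability measure $\mu$ with $\|\rho(\mu)\|<1$. Let $\mu_k$ be its $2k$-th convolution power. Put
$$w=\sum_g\epsilon_g\,\mu_k(g)^{1/2}\delta_g\,,\qquad x=f*w*f\,,$$
where the $\epsilon_g$ are independent random signs. Then $\|w\|_2=1$. Expanding and pairing the signs gives $\mathbb E\tr|x|^4\le\mathbb E\tr|w|^4\le3$. The operator $Py=\sum_g\mu(g)\,\delta_{g^{-1}}*y*\delta_g$ on $l^2(G)$ is self-adjoint and fixes $\delta_e$. Hence
$$\mathbb E\tr|x|^2=\langle P^{2k}f,f\rangle\ge\tr(f)^2 .$$
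By H\"older's inequality, $\mathbb E\tr|x|\ge\tr(f)^3/\sqrt3$. For each $k$ we fix signs such that $\|x\|_A\ge\tr(f)^3/\sqrt3$.

Given $\eta>0$, choose finitely supported $a,b$ with $\|f-a\|_2\le\eta$ and $\|a\|_1\|f-b\|_2\le\eta$. They do not depend on $k$, and the Cauchy--Schwarz inequality for $\tr$ gives $\|x-a*w*b\|_A\le2\eta$. For $v\in A(G)$ and $s,t\in G$, the function $g\mapsto|v(sgt)|^2$ has norm at most $\|v\|_A^2$ in $A(G)$. Therefore
$$\|(\delta_s*w*\delta_t)\,v\|_2^2=\sum_g\mu_k(g)|v(sgt)|^2\le\|\rho(\mu)\|^{2k}\|v\|_A^2\,.$$
It follows that $\|xv\|_A\le\bigl(2\eta+\|a\|_1\|b\|_1\|\rho(\mu)\|^k\bigr)\|v\|_A$. Take $\eta$ small, then $k$ large, and put $u=x/\|x\|_A$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
(i)$\Rightarrow$(ii) is \cite[Th.\,6.5]{LL}. The next two steps are as in \cite[Lemmas 1, 2]{Lo}. If $\Phi\mybox A(G)''=(0)$, then $A(G)\mybox\Phi=(0)$, hence $A(G)''\mybox\Phi=(0)$ and $\Phi$ is central. Such a $\Phi$ lies in $A(G)$ only if it is zero. This gives (ii)$\Rightarrow$(iii). For $y\in\VN(G)$ we have $\langle\Phi\mybox\Psi,y\rangle=\langle\Phi,vy\rangle$, where $v\in B_\rho(G)$ is the restriction of $\Psi$ to $C^*_\rho(G)$. Every $v\in B_\rho(G)$ occurs in this way, so (iii)$\Leftrightarrow$(iv).

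Now let $G$ be non-amenable. Being infinite dimensional, $\VN(G)$ contains pairwise orthogonal non-zero projections $f_1,f_2,\dots$\,. Let $u_i$ be given by Proposition 1 for $f_i$ and $\varepsilon=1/i$. Since the $u_i$ lie in orthogonal corners, they span a subspace $Y$ isometric to $l^1$, and $Y''=Y\oplus c_0^\perp$. Let $\Phi\in c_0^\perp$ have norm one. For every $j$, it is a weak* limit of elements in the unit ball of the span of $\{u_i:i\ge j\}$. These have multiplier norm at most $1/j$, so $\|\Phi\mybox\Psi\|\le\|\Psi\|/j$ for all $\Psi$. Thus $\Phi\mybox A(G)''=(0)$. Hence (iii) fails and $Y''$ is central.
\end{proof}

\medskip
We turn to Theorem 3. The group $H/H^n$ is a limit of groups acting on hyperbolic spaces, each of which describes one scale of its geometry. We use the construction of Delzant and Gromov \cite{DG}, in the form given by Coulon \cite{C}. Gromov products are written $(x|y)_z$, and $\delta$--hyperbolicity means the four point inequality.

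\begin{Pro}
There are absolute constants $\delta\ge1$, $\kappa\ge1$ and $\tau_0>0$ with the following property. Let $H$ be as in Theorem 2 and let $\tau\ge\tau_0$. For every sufficiently large odd $n$, the group $G=H/H^n$ is infinite and is the direct limit of epimorphisms $H=G_0\to G_1\to\cdots$. Each $G_k$ acts properly, cocompactly and isometrically on an unbounded geodesic $\delta$--hyperbolic space $(X_k,d)$. The space $X_0$ is a Cayley graph with edges of length at most $1$. For some $L\ge3\tau$ and all $k$, the following hold.
\begin{enumerate}
\item[(a)] For $t>0$ there is $K(t)$, independent of $k$, such that if $d(x,y)\ge\kappa+4t$, then at most $K(t)$ elements of $G_k$ move both $x$ and $y$ by at most $t$.
\item[(b)] The action of $G_k$ extends to an isometric action on a length space $(\dot X_k,\dot d)$ containing $X_k$, and $X_{k+1}$ is the quotient of $\dot X_k$ by the kernel of $G_k\to G_{k+1}$. On $X_k$ we have $\dot d\le d/L$, and $d\le L\pi\sinh(\dot d/2)$ wherever $\dot d<2\tau$.
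\item[(c)] $\dot X_k\setminus X_k$ is a disjoint union of open balls of radius $\tau$, the \emph{cones}, which are permuted by $G_k$. A cone $Z$ is attached along a set $Y_Z\subseteq X_k$, and each point of $Z$ has a nearest point of $X_k$ in $Y_Z$. The stabilizer of $Z$ is generated by a loxodromic isometry $h_Z$ of $X_k$, and $h_Z^n$ is trivial in $G_{k+1}$. Every $\langle h_Z\rangle$--orbit in $Y_Z$ is $\kappa$--dense in $(Y_Z,d)$.
\item[(d)] For $x\in X_k$, the quotient map sends the $\dot d$--ball of radius $\tau/20$ about $x$ isometrically onto the corresponding ball of $X_{k+1}$. Non-trivial elements of the kernel move $x$ by at least $\tau/5$ for $\dot d$.
\end{enumerate}
\end{Pro}

\begin{proof}
This is the sequence produced by the induction in \cite[Prop.\,7.1]{C} and \cite[Prop.\,10.1]{CS}. The space $\dot X_k$ is the cone-off of radius $\tau$ of $L^{-1}X_k$ along the cylinders of the short primitive loxodromic elements, and $L\to\infty$ with $n$. Items (b) and (c) describe this cone-off. The orbits in (c) are uniformly dense because a cylinder is a uniform neighbourhood of a quasi-geodesic line and $h_Z$ moves its points a uniformly bounded distance. Item (d) is part of the small cancellation theorem, see \cite[Th.\,9.4]{CS} or \cite[Th.\,4.12]{CSW}.

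The radius is called $\rho_0$ in the induction. The small cancellation theorem holds for all larger radii with the same $\delta$, and enlarging the radius affects only $L$, the least admissible $n$ and the bound for the injectivity radius (in \cite{CSe} the radius tends to infinity with $n$). The induction preserves a bound for the overlap of axes of short elements which depends on $\delta$ alone. It also preserves a positive lower bound for the injectivity radius, and the fact that elementary subgroups are cyclic, the finite ones having order at most $n$. This gives the uniform acylindricity (a), as in \cite[Prop.\,10.1]{CS}. The passage from $t=100\delta$ to general $t$ is \cite[Prop.\,5.31]{DGO}.
\end{proof}

Put $\beta(t)=\pi\sinh t$ and define absolute constants successively by
\begin{gather*}
\sigma=50\delta,\quad r=6\sigma,\quad W=\lceil r+10\beta(r)\rceil,\quad M_1=\beta(W+r),\\
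\lambda=5M_1,\quad \lambda_1=3(\kappa+32\lambda),\quad M=\beta(\lambda_1),\quad\theta=60M,\\
t_0=3\theta+\beta(4\theta)+2M,\quad\tau=\tau_0+21(t_0+M).
\end{gather*}
From now on $G$, $G_k$, $X_k$ and $L$ are given by Proposition 2 for this $\tau$, and $R=LM$. Constants denoted by $C$ may depend on $H$, $n$ and the indicated parameters, but never on the level $k$.

Let $o$ denote a vertex of $X_0$ and also its image in each $X_k$. For $g\in G_k$, put $\|g\|=d(o,go)$ and let $\bar g$ be the image of $g$ in $G$. On $G$ we define
$$|s|_k=\min\{\|g\|:g\in G_k,\ \bar g=s\},\qquad d_k(x,y)=|x^{-1}y|_k\,.$$
By (b), for $0<t\le\tau$,
\begin{equation}\label{scale}
|s|_{k+1}\le|s|_k/L\,,\qquad |s|_{k+1}\le t\ \Longrightarrow\ |s|_k\le L\beta(t).
\end{equation}
If $g\in G_k\setminus\{e\}$ and $\|g\|\le10R$, then by (d) its image in $G_{k+1}$ has the same two properties. So $\bar g\ne e$. Consequently every $s$ with $|s|_k\le R$ has a unique lift $\tilde s\in G_k$ with $\|\tilde s\|\le R$, and relations of length at most ten among such elements hold for their lifts.

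The {\it depth} $D(y)$ of $y\in X_k$ is its distance from the image of $X_{k-1}$, with $D=0$ on $X_0$. It is $G_k$--invariant and $1$--Lipschitz, and it equals the $\dot d$--distance from any lift of $y$ to $X_{k-1}$.

\begin{Lem}
One can attach to each $y\in X_k$ a set $\Gamma(y)\subseteq G_k$ of at most $n$ elements such that:
\begin{enumerate}
\item[(i)] $d(y,go)\le2\tau+2$ for all $g\in\Gamma(y)$, and $d(y,go)\le D(y)+2$ for some $g\in\Gamma(y)$;
\item[(ii)] if $g\in G_k$ and $d(y,gy')<D(y)$, then $\Gamma(y)=g\,\Gamma(y')$.
\end{enumerate}
\end{Lem}

\begin{proof}
By induction, points of depth zero lie within $1$ of $G_ko$, and all points lie within $\tau+1$ of it. If $D(y)=0$, take for $\Gamma(y)$ a suitable singleton. For one cone $Z$ in each $G_{k-1}$--orbit, choose $g\in G_{k-1}$ with $d(go,Y_Z)\le\tau+1$. For $y$ in the image of $Z$, let $\Gamma(y)$ be the image of $\langle h_Z\rangle g$ in $G_k$, and extend this equivariantly. Then (i) follows from (b) and (c). In (ii), a geodesic from $y$ to $gy'$ stays in the image of one cone.
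\end{proof}

We shall use two standard consequences of the four point inequality.
\begin{enumerate}
\item[(H1)] If $y\in[x,z]$, $y'\in[x',z']$ and $d(x,y)=d(x',y')\le(z|z')_x$, then $d(y,y')\le3d(x,x')+4\delta$.
\item[(H2)] Let two geodesics have their initial points within $t$ of each other, and likewise their end points. A subsegment of the first which stays $2t+50\delta$ away from its ends is pointwise $20\delta$--close to a subsegment of the second with the same length and direction.
\end{enumerate}

In a hyperbolic space, the geodesics towards a remote point give coherent directions at nearby points. The next lemma provides a substitute in $G$. A {\it $k$--field} on $P\subseteq G$ is a map $\xi:P\to X_k$ such that
$$(\xi(x)\,|\,\tilde s\,\xi(xs))_o\ge2R\qquad\text{whenever }x,xs\in P,\ |s|_k\le R .$$
In particular $d(o,\xi(x))\ge2R$. For such $x$ and $s$, the four point inequality shows that $(\xi(x)|\tilde so)_o$ and $(\tilde s\xi(xs)|\tilde so)_o$ differ by at most $\delta$. Equivalently,
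\begin{equation}\label{cut}
\bigl|\,(\xi(x)|\tilde so)_o+(\xi(xs)|\tilde s^{-1}o)_o-|s|_k\,\bigr|\le\delta .
\end{equation}

\begin{Lem}
Let $F\subseteq G$ be finite and $k\ge0$. There is a random partition of $F$, with a $k$--field on each part, such that any two points with $d_k(x,x')\le R$ lie in the same part with probability at least $9/10$.
\end{Lem}

\begin{proof}
For large $k'$, the elements $x\in F$ have lifts $\hat x\in G_{k'}$ with $\|\hat x\|\le R/2$. Then $\xi(x)=\hat x^{-1}\xi_0$ is a $k'$--field for any $\xi_0\in X_{k'}$ with $d(o,\xi_0)\ge3R$.

We show that a finite set $P$ with an $(i+1)$--field $\xi'$ splits randomly into two sets with $i$--fields, in such a way that $x,x'$ are separated with probability at most $3d_{i+1}(x,x')/\theta$. Applying this for $i=k'-1,\dots,k$ proves the lemma, since for $d_k(x,x')\le R$ these probabilities add up to at most $6M/\theta=1/10$.

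Let $y(x)\in X_{i+1}$ be the point at distance $t_0$ from $o$ on a geodesic to $\xi'(x)$. Put $\phi(x)=D(y(x))\in[0,t_0]$. By (H1),
$$|\phi(x)-\phi(x')|\le3d_{i+1}(x,x')+4\delta$$
when $d_{i+1}(x,x')\le R$, and this is trivial otherwise. Hence
$$\phi^*(x)=\min_{x'\in P}\bigl(\phi(x')+3d_{i+1}(x,x')\bigr)$$
is $3$--Lipschitz for $d_{i+1}$ and satisfies $\phi-4\delta\le\phi^*\le\phi$. Choose $\vartheta$ uniformly in $[\theta,2\theta]$, and split $P$ into $P'=\{\phi^*>\vartheta\}$ and $P''=\{\phi^*\le\vartheta\}$. The separation probability is as required.

Let $\dot y(x)\in\dot X_i$ be the lift of $y(x)$ at distance $t_0$ from $o$. Suppose that $x,xs\in P$ and $|s|_i\le R$, and let $\tilde s\in G_i$ be the lift. Then $\dot d(o,\tilde so)\le M$, so $\dot y(x)$ and $\tilde s\dot y(xs)$ both lie in the ball of (d). By (H1) in $X_{i+1}$,
\begin{equation}\label{near}
\dot d(\dot y(x),\tilde s\dot y(xs))\le3M+4\delta<\theta .
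\end{equation}

For $x\in P'$, the point $\dot y(x)$ lies in a cone $Z(x)$, at depth greater than $\theta$. If also $xs\in P'$, then \eqref{near} gives $Z(x)=\tilde sZ(xs)$. The stabilizers of cones are cyclic, so their generators can be chosen with $h_{gZ}=gh_Zg^{-1}$. Put $\xi(x)=h_{Z(x)}^jo$, with $j$ so large that $d(o,\xi(x))\ge3R$ for all $x\in P'$. Since $d(\xi(x),\tilde s\xi(xs))=\|\tilde s\|\le R$, this is an $i$--field on $P'$.

For $x\in P''$, choose $\xi(x)\in X_i$ with $\dot d(\xi(x),\dot y(x))<3\theta$. By (b), $d(o,\xi(x))\ge L(t_0-3\theta)$. If also $xs\in P''$, then $\dot d(\xi(x),\tilde s\xi(xs))<7\theta$, and so $d(\xi(x),\tilde s\xi(xs))\le L\beta(4\theta)$. The Gromov product of these two points is therefore at least $L(t_0-3\theta-\beta(4\theta))=2R$.
\end{proof}

Call $t\in G$ {\it long} if $|t|_k>\lambda_1$ for some $k$, and let $k(t)$ be the largest such $k$. By \eqref{scale}, $|t|_{k(t)}\le R$. The following lemma is our only use of acylindricity.

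\begin{Lem}
There is a constant $K_1$ such that every finite $F\subseteq G$ carries a relation $\to$ with the following properties.
\begin{enumerate}
\item[(i)] If $x,xt\in F$ and $t$ is long, then $x\to xt$ or $xt\to x$.
\item[(ii)] For $y\in F$ and long $t$, at most $K_1$ points $x\in F$ satisfy both $d_{k(t)}(x,y)\le\lambda$ and $x\to xt$.
\end{enumerate}
\end{Lem}

\begin{proof}
For each level fix a random partition with fields, as in Lemma 2. Let $x,xt\in F$ with $t$ long, and work at level $k=k(t)$. Say that $x$ {\it points to} $xt$ if $(\xi(x)|\tilde to)_o\ge\lambda_1/3$. Write $x\to xt$ if this has probability at least $9/20$. By \eqref{cut}, if $x$ and $xt$ lie in the same part, then one of them points to the other. This proves (i).

For each $x$ as in (ii), the probability that $x$ points to $xt$ and lies in the same part as $y$ exceeds $1/3$. So there is an outcome in which this happens for at least a third of these $x$. Let $w\in[o,\tilde to]$ and $w'\in[o,\xi(y)]$ be the points at distance $\lambda_1/3$ from $o$. For each $x=ys$ in that third, two applications of (H1) give $d(\tilde sw,w')\le3\lambda+8\delta\le4\lambda$. For two such points $ys_1,ys_2$, the element $\tilde s_1^{-1}\tilde s_2$ thus moves both $o$ and $w$ by at most $8\lambda$. As $d(o,w)=\kappa+32\lambda$, property (a) gives (ii) with $K_1=3K(8\lambda)$.
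\end{proof}

Geodesics in $X_k$ can only be compared up to an error of order $\delta$. We now show that nearby geodesics agree at a much finer scale, at the price of a bounded number of choices. This is in the spirit of the canonical representatives of Rips and Sela \cite{RS}. A {\it segment} is a geodesic $\gamma:[0,W]\to X_k$. Two segments are {\it parallel} if $d(\gamma(i),\gamma'(i))\le\sigma$ for $i=0,1,\dots,W$.

\begin{Lem}
For $0\le j\le k$, one can attach to each segment $\gamma$ in $X_k$ a set $\Lambda_j(\gamma)\subseteq G$, of cardinality bounded independently of $k$ and $\gamma$, with the following property. If $g\in G_k$ and $\gamma$, $g\gamma'$ are parallel, there are $z\in\Lambda_j(\gamma)$ and $z'\in\Lambda_j(\gamma')$ with
$$d_{k-j}(z,\bar gz')\le r .$$
If moreover $w\in G_k$ satisfies $d(\gamma(W),wo)\le r$, we can arrange that $d_k(z,\bar w)\le2M_1$.
\end{Lem}

\begin{proof}
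Let $\Lambda_0(\gamma)$ be the image in $G$ of $\bigcup_{i=0}^W\Gamma(\gamma(i))$. Call $\gamma$ {\it shallow} if $D(\gamma(i))\le2\sigma$ for $i=0,\dots,W$. In that case fix $x\in\Gamma(\gamma(0))$ and $y\in\Gamma(\gamma(W))$ such that $xo$ and $yo$ are within $2\sigma+2$ of the respective end points. Put $s=\bar x^{-1}\bar y$. Then $W-r\le|s|_k\le W+r$. For $k\ge1$, \eqref{scale} gives
$$10L\beta(r)\le|s|_{k-1}\le LM_1\le R .$$

Let $j\ge1$. If $\gamma$ is not shallow, put $\Lambda_j(\gamma)=\Lambda_0(\gamma)$. If it is shallow, fix a geodesic $[o,\tilde so]$ in $X_{k-1}$. Let $\Lambda_j(\gamma)$ be the union of $\Lambda_0(\gamma)$ and the sets $\bar x\Lambda_{j-1}(\alpha)$, where $\alpha$ runs over the segments of this geodesic that start at integer distance from $o$. There are at most $R+1$ of these, so the cardinalities are bounded. Induction on $j$, using $L\ge3\tau$, gives
$$|z|_k\le d(o,\gamma(0))+3\tau\quad(z\in\Lambda_j(\gamma)),\qquad d_k(z,\bar x)\le M_1+1\quad(z\in\bar x\Lambda_{j-1}(\alpha)).$$

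Now let $\gamma$ and $g\gamma'$ be parallel. Suppose first that $D(\gamma(i))>\sigma$ for some $i$. Then $\Gamma(\gamma(i))=g\Gamma(\gamma'(i))$, and we can take $z=\bar gz'$ to be the image of any element of this set. If $w$ is given, then $D(\gamma(i))\le W+r$, and Lemma 1(i) allows a choice with $d_k(z,\bar w)\le2(W+r)+2\le2M_1$.

Otherwise both segments are shallow. Let $x',y',s'$ be the data of $\gamma'$. The elements $u=\bar x^{-1}\bar g\bar x'$ and $v=\bar y^{-1}\bar g\bar y'$ satisfy $|u|_k,|v|_k\le r$. For $j=0$, take $z=\bar y$ and $z'=\bar y'$.

For $j\ge1$ we have $|u|_{k-1},|v|_{k-1}\le L\beta(r)$, and the relation $us'=sv$ lifts to $G_{k-1}$. So the corresponding ends of the geodesics $[o,\tilde so]$ and $\tilde u[o,\tilde s'o]$ are within $L\beta(r)$ of each other. By (H2), these geodesics contain parallel segments $\alpha$ and $\tilde u\alpha'$ of the kind used in the definition. By induction, there are $z_1\in\Lambda_{j-1}(\alpha)$ and $z_1'\in\Lambda_{j-1}(\alpha')$ with $d_{k-j}(z_1,uz_1')\le r$. Take $z=\bar xz_1$ and $z'=\bar x'z_1'$. If $w$ is given, then $d_k(z,\bar w)\le M_1+1+W+2r\le2M_1$.
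\end{proof}

The rest of the argument is a counting problem. An {\it edge} is a pair $(a,b)\in G\times G$, and its {\it label} is $a^{-1}b$. For a finite set $E$ of edges, let $A_E$, $B_E$ and $S_E$ be the sets of first vertices, second vertices and labels. Let $E|_T$ be the set of edges of $E$ with label in $T$. Put
$$\nu(E)=\max_{\emptyset\ne E'\subseteq E}\frac{|E'|}{(|A_{E'}|\,|B_{E'}|\,|S_{E'}|)^{1/2}}\,,\qquad \nu_N=\sup_{|S_E|\le N}\nu(E),$$
with $\nu(\emptyset)=0$. The function $\nu$ is monotone and subadditive. Since $|E|\le|S_E|\min(|A_E|,|B_E|)$, we have $1\le\nu(E)\le|S_E|^{1/2}$ for $E\ne\emptyset$. Our aim is to show that $\nu_N$ grows more slowly than any power of $N$. The next lemma uses the ball growing method of Awerbuch and Peleg \cite{AP}.

\begin{Lem}
Let $|S_E|\le N$, let $h>0$, and let $t\ge1$ be an integer. Let $d',d''$ be pseudometrics on $S_E$. Suppose that the labels of edges with a common first vertex have $d'$--distance at most $h$, and that those of edges with a common second vertex have $d''$--distance at most $h$. Then
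$$\nu(E)\le(1+N^{1/t}\log N)^2\max_T\nu(E|_T),$$
where $T$ runs over the subsets of $S_E$ of diameter at most $2th$ for both pseudometrics.
\end{Lem}

\begin{proof}
Consider $d'$ and pick a point. For some $0\le i<t$, the ball of radius $(i+1)h$ about it has at most $N^{1/t}$ times as many points as the ball of radius $ih$. Make the smaller ball a block, delete the larger one, and continue in what remains. This yields blocks of diameter at most $2th$, at mutual distance greater than $h$, which cover at least the proportion $N^{-1/t}$ of the points. Give these blocks one colour and repeat with the uncoloured points. At most $1+N^{1/t}\log N$ colours are needed. Do the same for $d''$.

Let $E'\subseteq E$ have all its labels in one $d'$--colour and one $d''$--colour. The labels at a first vertex then lie in a single $d'$--block $P$, and those at a second vertex in a single $d''$--block $Q$. This partitions $A_{E'}$ into sets $A_P$ and $B_{E'}$ into sets $B_Q$. By Cauchy--Schwarz,
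$$\sum_{P,Q}\bigl(|A_P|\,|B_Q|\,|S_{E'}\cap P\cap Q|\bigr)^{1/2}\le(|A_{E'}|\,|B_{E'}|\,|S_{E'}|)^{1/2}.$$
Hence $\nu(E')\le\max_{P,Q}\nu(E|_{P\cap Q})$. Now sum over the pairs of colours.
\end{proof}

A set $T\subseteq G$ is a {\it $k$--cluster} with {\it base} $(u,v)\in G\times G$ if $|u^{-1}sv|_k\le\lambda$ for all $s\in T$. A $k$--cluster is also a $(k+1)$--cluster, and every finite set is a $k$--cluster for large $k$. For fixed $k$, the $k$--clusters have bounded cardinality, because $G_k$ acts properly.

To descend one level we cut each edge at the centre of a tripod, as in Haagerup's inequality for free groups \cite{H}.

\begin{Pro}
For $\eta>0$ there is $C$ with the following property. If $S_E$ is a $(k+1)$--cluster with at most $N$ elements, then
$$\nu(E)\le CN^\eta\max_T\nu(E|_T),$$
where $T$ runs over the $k$--clusters contained in $S_E$.
\end{Pro}

\begin{proof}
Fix an integer $j>2/\eta$. If $k<j$, then $|S_E|$ is bounded and there is nothing to prove. So let $k\ge j$. The hypothesis passes to subsets of $E$, so it suffices to bound $|E|/(|A_E||B_E||S_E|)^{1/2}$. Replacing each edge $(a,b)$ by $(au,bv)$, where $(u,v)$ is a base, we may assume by \eqref{scale} that $|s|_k\le R$ on $S_E$.

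Apply Lemma 2 to $A_E\cup B_E$. Fix an outcome in which at least half of the edges have both vertices in the same part, and keep only those edges. Divide them into at most $(R+1)^2$ classes according to the integers
$$i=\lfloor(\xi(a)|\tilde so)_o\rfloor,\qquad i'=\lfloor(\xi(b)|\tilde s^{-1}o)_o\rfloor\qquad(s=a^{-1}b),$$
and consider one class. Fix geodesics $\gamma_a$, $\gamma_b'$ and $\gamma_s$ from $o$ to $\xi(a)$, $\xi(b)$ and $\tilde so$, and put $\gamma_s'(t)=\tilde s^{-1}\gamma_s(|s|_k-t)$. By (H1), $\gamma_a$ and $\gamma_s$ are $4\delta$--close up to time $i$, and $\gamma_b'$ and $\gamma_s'$ are $4\delta$--close up to time $i'$. By \eqref{cut}, $d(\gamma_s(i),\tilde s\gamma_s'(i'))\le\delta+2$.

For a geodesic $\gamma$ starting at $o$, let $U(\gamma,i)\subseteq G$ consist of $e$, the image of $\Gamma(\gamma(i))$ and, if $i\ge W$, the set $\Lambda_j(\gamma|_{[i-W,i]})$. We claim that for each edge of the class there are
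$$u_a\in U(\gamma_a,i),\quad u_s\in U(\gamma_s,i),\quad v_s\in U(\gamma_s',i'),\quad v_b\in U(\gamma_b',i')$$
such that
\begin{equation}\label{agree}
d_{k-j}(u_a,u_s)\le r,\qquad d_{k-j}(v_b,v_s)\le r,\qquad|u_s^{-1}sv_s|_k\le4M_1 .
\end{equation}

If $D(\gamma_s(i))>\sigma$, then Lemma 1(ii) gives
$$\Gamma(\gamma_a(i))=\Gamma(\gamma_s(i))=\tilde s\,\Gamma(\gamma_s'(i'))=\tilde s\,\Gamma(\gamma_b'(i')).$$
We take $u_a=u_s$ in the image of this set, and $v_b=v_s=s^{-1}u_s$.

Otherwise choose $w\in G_k$ with $d(\gamma_s(i),wo)\le\sigma+2$. Lemma 4 gives $u_a,u_s$ satisfying the first inequality in \eqref{agree} and $d_k(u_s,\bar w)\le2M_1$; if $i<W$, we simply take $u_a=u_s=e$. Since $d(\gamma_s'(i'),\tilde s^{-1}wo)\le r$, the same argument gives $v_b,v_s$ satisfying the second inequality and $d_k(v_s,s^{-1}\bar w)\le2M_1$. This proves the claim.

Enumerate each of the lists $U(\cdot,\cdot)$, and subdivide the class according to the positions of the four elements in their lists. The number of subclasses is bounded. Within a subclass, $u_a$ depends only on $a$, $v_b$ only on $b$, and $u_s,v_s$ only on $s$. By \eqref{agree}, Lemma 5 applies with $t=j$, $h=2r$ and the pseudometrics $d_{k-j}(u_s,u_{s'})$ and $d_{k-j}(v_s,v_{s'})$.

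On each resulting set $T$, the points $u_s$ have $d_k$--diameter at most $4jr/L^j\le1$, and so do the points $v_s$. As $4M_1+2\le\lambda$, the set $T$ is a $k$--cluster with base $(u_{s_0},v_{s_0})$, for any $s_0\in T$. Finally, $(1+N^{1/j}\log N)^2\le CN^\eta$.
\end{proof}

Proposition 3 cannot simply be iterated, because the number of levels is not bounded in terms of $N$. We use Lemma 3 to arrange that each edge passes through only boundedly many levels before the number of labels drops by a power.

\begin{Pro}
For every $\varepsilon>0$ there is $C$ such that $\nu_N\le CN^\varepsilon$ for all $N$.
\end{Pro}

\begin{proof}
Let $0<c<1$ and $\eta>0$, and put $m=\lceil N^{1-c}\rceil$. Assume that $N$ is so large that every $0$--cluster has fewer than $m$ elements. We shall prove that
\begin{equation}\label{rec}
\nu_N\le C\bigl(N^{3c/2}+N^{3\eta}\nu_m\bigr),
\end{equation}
where $C$ does not depend on $N$. This suffices. Indeed, for $\varepsilon<1$ take $c=\varepsilon/2$ and $\eta=\varepsilon^2/12$. Choose $N_0$ such that, for $N\ge N_0$, the estimate \eqref{rec} holds, $m<N$, and $CN^{-\varepsilon/4}+2CN^{-\varepsilon^2/4}\le1$. Induction then gives $\nu_N\le N_0^{1/2}N^\varepsilon$ for all $N$.

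Let $E\neq\emptyset$ have at most $N$ labels. Write $A,B,S$ for $A_E,B_E,S_E$ and put $\Omega=(|A||B||S|)^{1/2}$. We have to bound $|E|/\Omega$ by the right side of \eqref{rec}. We may assume that $|S|\ge m$.

\smallskip
{\it Step 1: choice of clusters.} Choose successively disjoint $m$--element subsets $S_1,\dots,S_J$ of $S$, until fewer than $m$ labels remain. At each stage take $S_j$ to be a $k_j$--cluster, with $k_j$ as small as possible. Let $(u_j,v_j)$ be its base. Then $Jm\le|S|$, $J\le N^c$ and $1\le k_1\le\dots\le k_J$. By minimality,
\begin{equation}\label{min}
\text{a $k$--cluster contains fewer than $m$ elements of }\textstyle\bigcup_{k_j>k}S_j\,.
\end{equation}
An edge $(a,b)$ with label in $S_j$ is said to have {\it index} $j$ and {\it level} $k_j$. It satisfies $d_{k_j}(au_j,bv_j)\le\lambda$. At most $\nu_m\Omega$ edges have no index.

For $a\in A$, let $I(a)$ be the set of those $i$ for which at least $|E|/(8J|A|)$ edges of index $i$ have first vertex $a$. Define $I'(b)$ for $b\in B$ in the same way, with $|E|/(8J|B|)$. At most $|E|/4$ edges $(a,b)$ have an index outside $I(a)\cap I'(b)$.

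\smallskip
{\it Step 2: bad edges.} Call $(a,b)\in E$ {\it good} if
\begin{equation}\label{good}
d_{\max(k_i,k_{i'})}(au_i,bv_{i'})\le\lambda_1\qquad\text{for all }i\in I(a),\ i'\in I'(b),
\end{equation}
and {\it bad} otherwise. Apply Lemma 3 to the set of all points $au_i$ and $bv_i$. Suppose that an edge with label $s$ violates \eqref{good} for $i,i'$. Then $t=u_i^{-1}sv_{i'}$ is long with $k(t)\ge k_i,k_{i'}$. Hence $au_i\to bv_{i'}$ or $bv_{i'}\to au_i$.

Fix such $i,i',s$, and let $A^*$ be the set of all $a$ with $i\in I(a)$ and $au_i\to au_it$. Count the edges of index $i$ with first vertex in $A^*$. There are at least $|A^*||E|/(8J|A|)$ of them. By Lemma 3(ii) with $y=b^*v_i$, each $b^*\in B$ is the second vertex of at most $K_1$ of them. So $|A^*|\le8JK_1|A||B|/|E|$.

The other orientation is symmetric, and an edge is determined by its label and either vertex. Summing over $i,i',s$, we find at most $16K_1J^3\Omega^2/|E|$ bad edges. If this number exceeds $|E|/4$, then $|E|\le8K_1^{1/2}N^{3c/2}\Omega$ and we are done. Otherwise
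$$|E|\le2\nu_m\Omega+2|E_1|,$$
where $E_1$ is the set of good edges $(a,b)$ with an index in $I(a)\cap I'(b)$. It remains to show that $|E_1|\le CN^{3\eta}\nu_m\Omega$.

\smallskip
{\it Step 3: a single level.} Let $E^k$ be the set of edges in $E_1$ of level $k$. We claim that
\begin{equation}\label{single}
\nu(E^k)\le CN^{2\eta}\nu_m\,.
\end{equation}
For labels $s\in S_j$ and $s'\in S_{j'}$ of $E^k$, put $d'(s,s')=d_k(u_j,u_{j'})$ and $d''(s,s')=d_k(v_j,v_{j'})$. If $(a,b),(a,b')\in E^k$ have indices $j,j'$, then \eqref{good} gives
$$d_k(u_j,u_{j'})\le d_k(au_j,bv_j)+d_k(bv_j,au_{j'})\le2\lambda_1 .$$
The same argument applies to a common second vertex. So Lemma 5, with $h=2\lambda_1$ and a fixed integer $t>2/\eta$, reduces the claim, at the cost of a factor $CN^\eta$, to label sets $T$ on which $|u^{-1}sv|_k\le8t\lambda_1+\lambda$ for some $u,v$.

Such a set is a $(k+t')$--cluster, where $t'$ depends only on $t$. Apply Proposition 3 to it $t'+1$ times, with exponent $\eta/(t'+1)$. At the cost of another factor $CN^\eta$, we arrive at $(k-1)$--clusters of labels of $E^k$. By \eqref{min}, these have fewer than $m$ elements. This proves \eqref{single}.

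\smallskip
{\it Step 4: jumps.} Put $w(a,k)=|\{i\in I(a):k_i\le k\}|$, and define $w'(b,k)$ likewise. Call $k$ a {\it jump} of $a$ if $w(a,k)>2w(a,k-2)$, and similarly for $b$. Treating even and odd $k$ separately, we see that a vertex has at most $2+2\log_2J$ jumps. Let $A^k$ be the set of $a\in A$ having a jump at $k$. The label sets $S_{E^k}$ are disjoint. By \eqref{single} and Cauchy--Schwarz, the number of edges in $E_1$ whose level is a jump of their first vertex is at most
$$CN^{2\eta}\nu_m\sum_k\bigl(|A^k||B||S_{E^k}|\bigr)^{1/2}\le CN^{2\eta}\nu_m(2+2\log_2J)^{1/2}\,\Omega .$$
The same bound holds for second vertices.

\smallskip
{\it Step 5: the remaining edges.} An edge $(a,b)\in E_1$ of level $k$ which has not yet been counted satisfies $1\le w(a,k)\le2w(a,k-2)$, and likewise at $b$. Divide these edges into at most $(1+\log_2J)^2$ classes, according to the powers $x,y$ of $2$ with
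$$x\le w(a,k-2)<2x,\qquad y\le w'(b,k-2)<2y .$$
Let $E_2$ be one class. We estimate it in two ways.

First, fewer than $4x$ indices occur in $E_2$ at each first vertex, and fewer than $4y$ at each second vertex. Estimating the edges of each index separately and using Cauchy--Schwarz, we get
\begin{equation}\label{first}
|E_2|\le4\nu_m\bigl(m\,xy\,|A||B|\bigr)^{1/2}.
\end{equation}

Secondly, let $A_i$ be the set of $a\in A_{E_2}$ for which $i$ is among the $x$ smallest elements of $I(a)$. Define $B_{i'}$ similarly, using $y$ and $I'(b)$. Each edge of $E_2$ lies in exactly $xy$ of the sets $E_{ii'}=E_2\cap(A_i\times B_{i'})$. Put $k^*=\max(k_i,k_{i'})$. The edges in $E_{ii'}$ have level at least $k^*+2$. By \eqref{good} and \eqref{scale}, their labels form a $(k^*+1)$--cluster with base $(u_i,v_{i'})$. By \eqref{min}, there are fewer than $m$ such labels. Therefore
\begin{equation}\label{second}
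xy\,|E_2|\le\nu_m\,m^{1/2}\sum_{i,i'}(|A_i||B_{i'}|)^{1/2}\le\nu_m\,J\bigl(m\,xy\,|A||B|\bigr)^{1/2}.
\end{equation}

Multiplying \eqref{first} and \eqref{second} gives $|E_2|^2\le4\nu_m^2\,Jm|A||B|\le4\nu_m^2\Omega^2$. Together with Step 4, this bounds $|E_1|$ as required and proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $\|u\|_A\le1$. There are non-negative functions $f,g$ in the unit ball of $l^2(G)$ with $|u(s)|\le\sum_af(a)g(as)$. For a set $S$ of $N$ elements, consider the sum
$$\sum_{a^{-1}b\in S}f(a)g(b).$$
The terms with $g(b)\le2f(a)/N$ contribute at most $2$, and so do those with $f(a)\le2g(b)/N$. Put $A_i=\{2^i\le f<2^{i+1}\}$ and $B_j=\{2^j\le g<2^{j+1}\}$. The other terms have $(a,b)\in A_i\times B_j$ with $|i-j|\le\log_2N$. By Proposition 4, they contribute at most
$$CN^{1/2+\varepsilon}\sum_{|i-j|\le\log_2N}2^i|A_i|^{1/2}\,2^j|B_j|^{1/2}\le CN^{1/2+\varepsilon}(1+2\log_2N).$$
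Hence the $N$-th largest value of $|u|$ is at most $CN^{-1/2+2\varepsilon}$, with $C$ depending on $\varepsilon$ but not on $u$. As $\varepsilon$ is arbitrary, the unit ball of $A(G)$ is bounded in $l^q(G)$ for every $q>2$. Taking pointwise limits extends this to $B_\rho(G)$. The statement on convolution is the dual form.
\end{proof}

The last step is the principle that a Kunze--Stein property implies regularity, which Losert used for radial functions and hypergroups in \cite[Rem.\,4]{Lo}.

\begin{proof}[Proof of Theorem 2]
Let $A$ be a Banach algebra of functions on $G$ with continuous inclusions $l^q(G)\subseteq A\subseteq l^{2q}(G)$, where $1<q<\infty$. Since $l^{2q}(G)$ is reflexive, the second inclusion extends to a map $\Phi\mapsto\hat\Phi$ from $A''$ to $l^{2q}(G)$ which is weak*--to--weak continuous. Pointwise multiplication
$$l^{2q}(G)\times l^{2q}(G)\to l^q(G)\subseteq A$$
is separately weakly continuous. Taking iterated limits gives $\Phi\mybox\Psi=\hat\Phi\,\hat\Psi$. Thus $A''$ is commutative and $A$ is Arens regular.

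By Theorem 3, this applies to $A(G)$ and $B_\rho(G)$ with $q=2$. For $A_p(G)$, let $q=\max(p,p')$ and $q'=\min(p,p')$. The inclusion $l^q(G)\subseteq A_p(G)$ follows from the definition. Interpolation between $l^2*l^2\subseteq l^4$ and $l^1*l^\infty\subseteq l^\infty$ gives $l^{q'}*l^q\subseteq l^{2q}$. Inversion in $G$ gives the same with the factors interchanged. Hence $A_p(G)\subseteq l^{2q}(G)$.
\end{proof}

\begin{Cor}
Let $G$ be as in Theorem 2. For every $\varepsilon>0$ there is $c>0$ such that $|AS|\ge c\,|A|\,|S|^{1-\varepsilon}$ for all finite sets $A,S\subseteq G$.
\end{Cor}

\begin{proof}
Apply Proposition 4, with $\varepsilon/2$, to the $|A||S|$ edges $(a,as)$.
\end{proof}

\begin{Rem}
In particular, $|S^3|\ge c^2|S|^{3-2\varepsilon}$. Coulon and Steenbock \cite{CS} proved a lower bound of order $|S|^2$ for sets not contained in a finite cyclic subgroup. Their constant is independent of $n$, whereas ours is not. Following an observation of Button, they asked whether an exponent greater than $2$ can occur in a group that is not virtually nilpotent. Corollary 1 shows that it can.
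\end{Rem}

\begin{Rem}
The range of $q$ in Theorem 3 is optimal. If $A(G)\subseteq l^2(G)$, then $A(G)$ is reflexive, so $\VN(G)$ is finite dimensional and $G$ is finite.
\end{Rem}

\begin{Rem}
Theorems 1 and 2 show that both extreme sizes of the centre occur among infinite discrete groups, and they identify the groups with the smallest centre. We have no corresponding description of the groups with Arens regular Fourier algebra. For the Tarski monsters discussed in \cite[Rem.\,7]{Lo}, Theorem 1 gives $\Zt(A(G)'')\ne A(G)$, but we have not decided regularity.
\end{Rem}

\end{document}
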